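\documentclass[preprint,a4paper,11pt]{elsarticle}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Walk}{\textsc{Walk}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\Scan}{\textsc{Scan}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newdefinition{observation}[theorem]{Observation}
\newdefinition{claim}[theorem]{Claim}
\newproof{proof}{Proof}
\newcommand{\localqed}{\hfill$\diamond$}

\begin{document}

\title{Longest Common Subsequence in Polynomial Time and $\Order(\log^{2} n)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a longest common subsequence of two strings of length $n$ can be found exactly
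by a deterministic polynomial-time algorithm that uses $\Order(\log^{2} n)$ bits of space.
The best published space bound for a polynomial-time algorithm is $n^{1-\mathrm{o}(1)}$.
Our bounds also hold for edit distance and for longest increasing subsequence.
\end{abstract}

\begin{keyword}
longest common subsequence, edit distance, space-efficient algorithm, SC
\end{keyword}

\maketitle

\section{Introduction}

A \emph{common subsequence} of two strings is a string that each of them can be turned into by deleting symbols.
For instance, ``eory'' is a \emph{longest common subsequence} of ``memory'' and ``theory.''
For strings of length $n$, dynamic programming finds a longest common subsequence
in $\Order(n^{2})$ time with $\Order(n \log n)$ bits~\cite{WagnerF74,Hirschberg75},
and the exponent of the running time is optimal unless the strong exponential time hypothesis fails~\cite{AbboudBW15,BringmannK15}.
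Savitch's theorem~\cite{Savitch70} brings the space down to $\Order(\log^{2} n)$ bits, at the cost of $n^{\Order(\log n)}$ time.

Much less has been known about small space in polynomial time.
Cheng, Jin, Li, and Zheng~\cite{ChengJLZ20} achieved $\Order(\log^{4} n/\log\log n)$ bits for a $(1-\mathrm{o}(1))$-approximation,
and raised the question of an exact algorithm with $\Order(n^{1-\varepsilon})$ bits.
Kiyomi, Horiyama, and Otachi~\cite{KiyomiHO21} gave the first exact algorithm with $\mathrm{o}(n)$ bits,
namely $\Order(n \log^{1.5} n/2^{\sqrt{\log n}})$, and left that question open.
Their bound has the same form as the long-standing bound for directed reachability~\cite{BarnesBRS98}.
Chmel et al.~\cite{ChmelDKMR26} recently obtained a bound of this form in which almost all of the memory is catalytic.
The underlying problem is to find an optimal path in a weighted acyclic $n \times n$ grid.
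Reachability in such a grid is decidable in polynomial time with $\Order(n^{\varepsilon})$ bits for each fixed $\varepsilon>0$~\cite{ChakrabortyT17},
but that algorithm does not handle weights.

We show that the space bound of Savitch's theorem can be attained in polynomial time.
\begin{theorem}
\label{thm:main}
A deterministic algorithm computes a longest common subsequence of two strings of length $n$, and its length,
in $n^{\Order(1)}$ time with $\Order(\log^{2} n)$ bits of space.
\end{theorem}
In particular, the decision version belongs to $\mathrm{SC}^{2}$, the class defined by these simultaneous bounds.
This answers the question of~\cite{ChengJLZ20,KiyomiHO21},
and the exact algorithm needs less space than the approximation algorithm of~\cite{ChengJLZ20}.

\section{The algorithm}

We work on a RAM with read-only input and write-only output, and count the bits of working memory.
A \emph{word} is an integer of $\Order(\log n)$ bits, and each input symbol fits in a word. Logarithms are binary.

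Following~\cite{KiyomiHO21}, let $\Gamma_{m,n}$ be the digraph with vertices $v_{i,j}$ for $0 \le i \le m$ and $0 \le j \le n$,
in which $v_{i,j}$ has edges to those of $v_{i+1,j}$, $v_{i,j+1}$, $v_{i+1,j+1}$ that exist.
For strings $x_{1} \cdots x_{m}$ and $y_{1} \cdots y_{n}$,
give weight $1$ to the edges $(v_{i-1,j-1}, v_{i,j})$ with $x_{i} = y_{j}$, and weight $0$ to all other edges.
\begin{observation}[Folklore]
\label{obs:folklore}
The edges of weight $1$ on a longest $v_{0,0}$--$v_{m,n}$ path spell a longest common subsequence.
\end{observation}

Here is the idea of our algorithm.
Savitch's recursion has depth $\log n$ and tries about $n$ midpoints at each node.
We keep the depth logarithmic and make the degree constant.
With consistent tie-breaking, the optimal paths from the source form a tree without crossings.
Two disjoint paths of this tree therefore bound a corridor that no other path of the tree crosses.
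We recurse on corridors, cutting them crosswise into shorter ones and lengthwise into thinner ones.

The obstacle is that the boundary of a long thin corridor is too large to store and too expensive to recompute on demand.
We therefore do not tell a recursive call where its corridor runs.
The call is told how the corridor starts, and is promised that it is small.
It locates the corridor by tracking the border between the paths that come from the left part of the start and those that come from the right part.
It then explores outward from this border.
The call cannot tell when it has left the corridor, and what it computes outside may be wrong.
Two facts make such errors harmless.
Every reported path really exists, so it cannot beat an optimal one.
Also, when two reported paths cross, we can identify one that is not in the tree.
Finally, our subproblems have a bounded shape: a short corridor is fed by at most two thin ones, and each thin one starts from a short one.

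The use of non-crossing optimal paths for divide and conquer is classical~\cite{FuchsKU77,ApostolicoALM90}.
The border that we track is a bisector in an additively weighted Voronoi diagram, a notion used for planar graphs by Cabello~\cite{Cabello17}.
As in~\cite{KiyomiHO21}, we treat general weights and represent a subproblem by reference to its parent.

By Observation~\ref{obs:folklore}, Theorem~\ref{thm:main} is a consequence of the following lemma.
\begin{lemma}
\label{lem:main}
Let $1 \le m \le n$, and let $w \colon E(\Gamma_{m,n}) \to \mathbb{Z}$ be a weighting whose values are words
computable in $n^{\Order(1)}$ time with $\Order(\log n)$ bits.
Then a longest $v_{0,0}$--$v_{m,n}$ path can be output in order, together with its length,
in $n^{\Order(1)}$ time with $\Order(\log^{2} n)$ bits of space.
\end{lemma}
\begin{proof}
We first pass to shortest paths and remove the diagonal edges.
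Let $H$ be the least power of $2$ with $H \ge 4n$.
Take vertices $u_{i,j}$ for $i,j \ge 0$ and $i+j \le H$, with edges from $u_{i,j}$ to $u_{i+1,j}$ and $u_{i,j+1}$ when $i+j<H$.
Represent the edges of $\Gamma_{m,n}$ by the following paths, where $w$ stands for the weight of the represented edge:
\begin{align*}
 (v_{i,j},v_{i,j+1}) &:\quad u_{2i,2j} \xrightarrow{0} u_{2i,2j+1} \xrightarrow{-w} u_{2i,2j+2},\\
 (v_{i,j},v_{i+1,j}) &:\quad u_{2i,2j} \xrightarrow{-w} u_{2i+1,2j} \xrightarrow{0} u_{2i+2,2j},\\
 (v_{i,j},v_{i+1,j+1}) &:\quad u_{2i,2j} \xrightarrow{0} u_{2i,2j+1} \xrightarrow{-w} u_{2i+1,2j+1}
   \xrightarrow{0} u_{2i+1,2j+2} \xrightarrow{0} u_{2i+2,2j+2}.
\end{align*}
The edges on the path from $u_{2m,2n}$ to $u_{H-2n,2n}$ get weight $0$, and all remaining edges get weight $2H\max|w|+1$.
A shortest $u_{0,0}$--$u_{H-2n,2n}$ path avoids these heavy edges, and so it represents a longest path of $\Gamma_{m,n}$.

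Next we stretch the grid by the factor $N = H^{2}$, so that the recursion never has to cut a single edge.
Let $\Lambda$ have a vertex $(r,p)$ for each \emph{row} $0 \le r \le NH$ and \emph{position} $0 \le p \le H$.
It has all \emph{straight} edges $(r,p) \to (r+1,p)$, and the \emph{slanted} edges $(r,p) \to (r+1,p+1)$ for which $N$ divides $r$.
The straight and slanted edges leaving $(N(i+j),j)$ get the weights of $(u_{i,j},u_{i+1,j})$ and $(u_{i,j},u_{i,j+1})$, respectively.
All other edges get weight $0$.
Our task is to find a shortest path from $(0,0)$ to $(NH,2n)$ in $\Lambda$.
We think of rows as increasing downward and positions as increasing to the right, and write $P(r)$ for the position of a path $P$ in row $r$.

\paragraph{Subproblems}
A \emph{cell} $C$ with first row $a$ and last row $b>a$ is a private copy of a subgraph of $\Lambda$
whose vertices are all those of the rows $a,\dots,b$.
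Each row $r$ with $a \le r < b$ has a \emph{price} $\omega_{C}(r)$, which is a power of $2$, and we require
\begin{equation}
  \sum_{a \le r < b} 1/\omega_{C}(r) \le 1. \label{eq:prices}
\end{equation}
The cell also has two disjoint intervals of integers, its \emph{left port} and its \emph{right port}, in this order.
Each port is of one of two kinds.
\begin{itemize}
  \setlength{\itemsep}{0pt}
  \item It is a single position $p$, and the vertex $(a,p)$ has an initial weight. We call this vertex a \emph{seed}.
  \item It is attached to a \emph{child} cell with last row $a$.
  For each position $p$ in the port, the vertex $(a,p)$ of $C$ is identified with the vertex $(a,p)$ of the child.
\end{itemize}
A \emph{scheme of level $\ell \ge 0$} is a rooted tree of cells joined in this way, in which all prices are at least $2^{\ell}$.
Its \emph{depth}, the largest number of cells on a root-to-leaf path, must be at most $3$.
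Besides its weight, each edge and each seed carries an integer \emph{key}.
Keys play no role in optimality. We use them to measure areas.

A \emph{route} is a path in a scheme that starts at a seed.
Its weight and its key are the respective sums over its seed and its edges.
A vertex is \emph{live} if some route ends at it.
The \emph{canonical route} of a live vertex is the minimum-weight route obtained by going backward
and always taking the leftmost predecessor that attains the minimum.
Prefixes of canonical routes are canonical, so two canonical routes that meet agree up to the meeting point.
In particular, canonical routes that enter a cell through different ports are disjoint.

\begin{observation}
\label{obs:order}
Let $P$ be a canonical route and $Q$ a minimum-weight route, ending in the same row $s$ of a cell $C$, with $P(s) \le Q(s)$.
Then $P(r) \le Q(r)$ for all rows $r \le s$ of $C$.
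\end{observation}
Indeed, $P(r+1)<Q(r+1)$ implies $P(r) \le P(r+1) \le Q(r+1)-1 \le Q(r)$,
and $P(r+1)=Q(r+1)$ implies $P(r) \le Q(r)$ by the tie-breaking rule.

\paragraph{The promise}
Let $A_{\ell} = 2^{\ell}N^{2}$.
A \emph{frame} of a scheme of level $\ell$ chooses two \emph{walls} $L_{C}$ and $R_{C}$ for each cell $C$.
These are canonical routes that enter $C$ through its left and its right port, respectively, and end in its last row.
A vertex of $C$ is \emph{inside} $C$ if it is live and lies on or between the walls. We require the following.
\begin{itemize}
  \setlength{\itemsep}{0pt}
  \item[(F1)] If $C$ has rows $a,\dots,b$, then $\sum_{a \le r < b} \omega_{C}(r)\,(R_{C}(r)-L_{C}(r)) \le A_{\ell}$.
  \item[(F2)] A vertex that is inside $C$ and is shared with a child of $C$ is also inside that child.
\end{itemize}
By Observation~\ref{obs:order} and (F2), the canonical route of an inside vertex stays inside every cell that it crosses.
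Frames occur only in the analysis. The algorithm is never given one, and it is also run on schemes that have none.

We implement three queries on a scheme $\cS$. All of them concern vertices in the last row of the root cell.
\begin{itemize}
  \item $\Walk(\cS,v)$ either fails or describes a route $\sigma(v)$ ending at $v$, which depends only on $\cS$ and $v$.
  It reports the weight of $\sigma(v)$ and streams its positions in the rows of the root, from top to bottom.
  Given two such successful queries on schemes of the same level whose roots have the same rows and prices,
  a \emph{paired} $\Walk$ streams both routes together, row by row.
  All this holds even if there is no frame.

  \emph{Guarantee:} if $v$ is inside the root, then the query succeeds and $\sigma(v)$ is canonical.

  \item $\Split(\cS)$ fails or returns two vertices.

  \emph{Guarantee:} it returns the rightmost vertex whose canonical route enters the root through the left port,
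  and the leftmost vertex whose canonical route enters through the right port.

  \item $\Scan(\cS,p,d,K)$, for a position $p$, a direction $d$ (left or right), and an interval $K$, fails or returns a vertex.

  \emph{Guarantee:} let $v$ be the first live vertex, starting at $p$ and going in direction $d$, whose canonical route has its key outside $K$.
  If $v$ exists and all live vertices from $p$ to $v$ inclusive are inside the root, then the query returns $v$.
\end{itemize}
We prove by induction on the level that the guarantees hold for every frame of $\cS$.

This suffices for correctness.
Consider the scheme with one cell, consisting of the rows $1,\dots,NH$ of $\Lambda$, with all prices $NH=H^{3}$ and all keys $0$.
Its seeds are $(1,0)$ and $(1,1)$, with the weights of the edges from $(0,0)$ to them.
We give it the level $\ell_{0}=3\log H$.
The routes to $(NH,0)$ and $(NH,H)$ form a frame, since the sum in (F1) is at most $NH \cdot NH \cdot H = A_{\ell_{0}}$.
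Every live vertex is inside, so $\Walk$ applied to $(NH,2n)$ yields the desired path.

\paragraph{Level zero}
Suppose that a scheme of level $0$ has a frame.
The walls of a cell $C$ with rows $a,\dots,b$ are disjoint.
Hence \eqref{eq:prices}, (F1), and the Cauchy--Schwarz inequality give
\[
  (b-a)^{2} \le \Bigl(\sum_{a \le r<b} 1/\omega_{C}(r)\Bigr)\Bigl(\sum_{a \le r<b} \omega_{C}(r)\Bigr) \le A_{0} = N^{2}.
\]
So we may fail if some cell has $b-a>N$.
Otherwise, slanted edges leave at most one row of each cell, and at most $2^{3}$ maximal routes start at each seed.
We examine these $\Order(1)$ routes directly and answer all queries exactly, in polynomial time with $\Order(1)$ words.

\paragraph{Derived schemes}
From now on, $\cS$ has level $\ell \ge 1$.
For the analysis we fix a frame of $\cS$, if there is one. All statements about inside vertices assume this frame.

Every scheme $\cF$ that we construct is \emph{derived} from $\cS$, in the following sense.
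Each vertex of $\cF$ is a copy of a vertex of $\cS$ with the same row and position.
Each edge is a copy of an edge between the corresponding vertices of $\cS$, with the same weight and key.
Each seed has the weight and key of some route of $\cS$ to its original.
Thus every route of $\cF$ extends backward to a route of $\cS$ of the same weight.
In particular, the original of a live vertex is live.
A live vertex of $\cF$ is \emph{exact} if its canonical route has the same weight and key as the canonical route of its original.

\begin{claim}
\label{clm:copy}
Suppose that $\cF$ contains a copy $P'$ of a suffix of a canonical route of $\cS$, and that $P'$ starts at an exact vertex.
Then the last vertex of $P'$ is exact, and its canonical route in $\cF$ ends with $P'$.
\end{claim}
\begin{proof}
Minimum weights in $\cF$ are never smaller than in $\cS$, so they are equal along $P'$.
At a vertex of $P'$ other than the first, a predecessor attaining the minimum in $\cF$
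is therefore a copy of a predecessor attaining it in $\cS$.
The leftmost predecessor of the latter kind has its copy on $P'$, so this copy is the one chosen in $\cF$.
The keys then agree as well.
\localqed
\end{proof}

\paragraph{Blocks and tables}
We cut each cell $C$ into at most three \emph{blocks}, where consecutive blocks share a boundary row.
The first block is the longest initial part whose terms in \eqref{eq:prices} sum to at most $1/2$.
The second block is the step to the next row, and the third is the rest. Empty blocks are omitted.
As all prices are at least $2$, the terms of each block sum to at most $1/2$.
Hence a block still satisfies \eqref{eq:prices} after its prices are halved.
A route crosses at most nine blocks.
The \emph{area} of a route $P$ in a block of $C$ with rows $a',\dots,b'$ is $\sum_{a' \le r<b'} \omega_{C}(r)P(r)$.
We set $\Delta = A_{\ell}/64$.

For each boundary row $r$ of a block of $C$ we compute a \emph{table}.
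This is a list of disjoint intervals, each of which has at most nine \emph{suppliers}.
A supplier of an interval $J$ is either a seed of $C$ whose position is the only element of $J$,
or a derived scheme of level $\ell-1$ and depth at most $2$.
In the second case, its root has last row $r$, and the vertices of this row with positions in $J$ are copies of those of $C$.
We identify the vertices of a row with their positions when the row is clear.
The table is \emph{valid} if the following hold.
\begin{itemize}
  \setlength{\itemsep}{0pt}
  \item[(T1)] Every vertex of row $r$ inside $C$ lies in some interval.
  \item[(T2)] The canonical routes of two inside vertices in one interval start at the same seed,
  and their areas differ by at most $\Delta$ in each block that they cross.
  \item[(T3)] Every interval $J$ that contains an inside vertex has a \emph{faithful} supplier.
  This is a seed of $C$, or a scheme with a frame such that the copies of all inside vertices of $J$ are exact and inside its root.
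\end{itemize}
The algorithm does not need to know which suppliers are faithful.

\paragraph{The algorithm}
We process the cells, children first, and the blocks of each cell from top to bottom (see Algorithm~\ref{alg:tables}).
The table of the first row of $C$ is assembled from the two ports.
A seed contributes its own position, with itself as the supplier.
A child contributes its last table, with every interval intersected with the port and empty intervals dropped.
By (F2), this table is valid if the tables of the children are.

Now consider a block of $C$, and let $\cT$ be the table of its first row, which is valid by induction.
A \emph{probe} is a scheme whose root is a copy of the block with halved prices.
Its ports are two distinct intervals of $\cT$, and each port has one of its suppliers as its seed or child.
Probes are derived schemes of level $\ell-1$ and depth at most $3$, so we can query them recursively.

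\begin{claim}
\label{clm:probe}
Let $u<v$ be inside vertices in the last row of the block whose canonical routes pass through distinct intervals $J$ and $J'$ of $\cT$.
Then some probe has a frame whose root walls end at the copies of $u$ and $v$.
In this probe, every inside vertex of that row whose canonical route passes through $J \cup J'$
has an exact copy, whose canonical route is the same within the block.
\end{claim}
\begin{proof}
Take the ports $J$ and $J'$ with faithful suppliers. The second assertion follows from Claim~\ref{clm:copy}.
Use the canonical routes of the copies of $u$ and $v$ as the walls of the root, and keep the frames of the suppliers.
The new walls lie between those of $C$ and the prices are halved, so (F1) holds with $A_{\ell}/2=A_{\ell-1}$.
A live port vertex between the new walls is a copy of a vertex of $J \cup J'$ inside $C$. Thus (T3) gives (F2).
\localqed
\end{proof}

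We compute the table of the last row of the block in four steps.

\medskip\noindent
\emph{Step 1: selecting routes.}
For a vertex $v$ in the last row, we define a route $\sigma(v)$ of $\cS$ as follows.
Run $\Walk$ to the copy of $v$ on every probe.
Among the routes obtained, choose one of least weight, and among those, one of least area in the block.
Remaining ties are broken by a fixed order of the probes.
If the chosen route meets the first row of the block at $u$,
then $\sigma(v)$ is $\sigma(u)$ followed by the part of the chosen route in the block.
If no probe succeeds or $\sigma(u)$ is undefined, then so is $\sigma(v)$.
In the first row of $C$, the route $\sigma(u)$ is trivial for a seed, is taken from the child for a shared vertex, and is undefined otherwise.

We evaluate $\sigma(v)$ only on demand.
It is described by a seed and at most nine pairs of a probe and an endpoint.
Calling $\Walk$ on these pairs lets us traverse it and compute its areas and the weights and keys of its prefixes.

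\begin{claim}
\label{clm:select}
If $v$ is inside $C$, then $\sigma(v)$ is defined and canonical.
\end{claim}
\begin{proof}
One wall of $C$ enters through the port that the canonical route of $v$ does not use.
By (T1) and (T2), these two routes pass through distinct intervals of $\cT$.
By Claim~\ref{clm:probe} and the guarantee of $\Walk$, some probe returns a route
that has the true minimum weight and agrees with the canonical route in the block.
So the chosen route extends to a minimum-weight route of $\cS$, and its area in the block is at most that of the canonical route.
By Observation~\ref{obs:order} it is nowhere to the left of the canonical route, and hence the two coincide in the block.
Then $u$ is inside $C$, and $\sigma(u)$ is canonical by induction.
\localqed
\end{proof}

\medskip\noindent
\emph{Step 2: locating the corridor.}
Run $\Split$ on every probe, and regard the answers as vertices of $C$.
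Let $X$ be the set of returned vertices $v$ for which $\sigma(v)$ is defined and enters $C$ through the left port.
Define $Z$ in the same way for the right port.

While there are $x \in X$ and $z \in Z$ with $x>z$, we do the following.
The route $\sigma(x)$ enters $C$ to the left of $\sigma(z)$ and ends to its right.
The difference of their positions changes by at most $1$ per row, so they meet.
We find their first common vertex using one paired $\Walk$ for each block of $C$ that they cross.
If the weight of $\sigma(x)$ up to this vertex is at most that of $\sigma(z)$, we remove $z$ from $Z$.
Otherwise we remove $x$ from $X$.

When the loop ends, we store $x^{*}=\max X$ and $z^{*}=\min Z$ for this block. Note that $x^{*}<z^{*}$.
If either set is empty, the whole query on $\cS$ fails.

\begin{claim}
\label{clm:split}
If $\cS$ has a frame, then this step does not fail.
In the last row of the block, $x^{*}$ is the rightmost vertex whose canonical route enters $C$ through the left port,
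and $z^{*}$ is the leftmost one whose canonical route enters through the right port. Both are inside $C$.
\end{claim}
\begin{proof}
Let $x_{0}$ and $z_{0}$ be the two vertices described. They exist because the walls do.
By Observation~\ref{obs:order}, we have $x_{0}<z_{0}$, both are inside, and no live vertex lies strictly between them.
By (T1) and (T2), Claim~\ref{clm:probe} applies to them, and $\Split$ on the resulting probe returns their copies.
By Claim~\ref{clm:select}, initially $x_{0} \in X$ and $z_{0} \in Z$.

The loop never removes a vertex whose route $\sigma$ is canonical.
Indeed, $\sigma(x)$ reaches the first common vertex from the left predecessor, and $\sigma(z)$ from the right one.
If $\sigma(x)$ is no heavier there, then $\sigma(z)$ violates minimality or the tie-breaking rule.
If it is heavier, then $\sigma(x)$ violates minimality.
So $x_{0}$ and $z_{0}$ survive.
In the end, each $x \in X$ is live and smaller than $z_{0}$, and hence is at most $x_{0}$. Likewise each $z \in Z$ is at least $z_{0}$.
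\localqed
\end{proof}

\medskip\noindent
\emph{Step 3: forming intervals.}
We sweep to the right from $z^{*}$, and symmetrically to the left from $x^{*}$. We describe the first sweep.
If $\sigma(v)$ is defined, let $J(v)$ be the interval of $\cT$ through which it passes, and let $\alpha(v)$ be its area in the block.
A \emph{break for $q$} is a vertex $v>q$ such that $\sigma(v)$ is defined and
\[
  J(v) \ne J(q) \quad\text{or}\quad |\alpha(v)-\alpha(q)|>\Delta .
\]
Let $q_{0}=z^{*}$. Given $q_{s}$, collect the following candidates from every probe.
\begin{itemize}
  \setlength{\itemsep}{0pt}
  \item The vertices returned by $\Split$.
  \item The vertex returned by $\Scan$ to the right from $q_{s}$ with $K=[\alpha(q_{s})-\Delta,\,\alpha(q_{s})+\Delta]$.
  For this call only, we replace the keys of the probe.
  An edge of the root leaving $(r,p)$ gets the key $\omega_{C}(r)p$, and all other edges and all seeds get the key $0$.
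  The key of a route to the last row is then its area in the block.
\end{itemize}
Let $q_{s+1}$ be the smallest candidate that is a break for $q_{s}$, which we test using Step~1.
We stop when there is no such candidate, or after $|\cT|+64$ rounds, where $|\cT|$ is the number of intervals of $\cT$.
The new intervals are $[q_{0},q_{1}), [q_{1},q_{2}), \dots$, and the last one extends to position $H$.

\begin{claim}
\label{clm:intervals}
The new intervals satisfy (T1) and (T2).
\end{claim}
\begin{proof}
The intervals cover all positions except those strictly between $x^{*}$ and $z^{*}$, which are not live. This gives (T1).

Suppose that $q_{s}$ is inside and has an inside break, and let $v$ be the smallest inside break.
Every live vertex between $q_{s}$ and $v$ is inside, so $v$ is the smallest break of all.
We show that $v$ is a candidate, so that $q_{s+1}=v$.

If $J(v) \ne J(q_{s})$, let $u$ be the last live vertex before $v$. Then $J(u)=J(q_{s})$.
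Apply Claim~\ref{clm:probe} to $u$ and $v$. On the resulting probe, $\Split$ returns their copies.

If $J(v)=J(q_{s})$, apply Claim~\ref{clm:probe} to $x^{*}$ and $v$.
This is possible by (T2), because their canonical routes enter $C$ through different ports.
In the resulting probe, the live vertices from $q_{s}$ to $v$ are inside the root and include the copy of $v$.
Their originals are inside $C$ and have canonical routes through $J(v)$, so their keys are the corresponding values of $\alpha$.
Hence $\Scan$ returns the copy of $v$.

On inside vertices, $J(\cdot)$ and $\alpha(\cdot)$ are nondecreasing by Observation~\ref{obs:order},
and $\alpha$ varies by at most $A_{\ell}=64\Delta$ by (F1).
Thus fewer than $|\cT|+64$ rounds produce an inside vertex,
and the limit on the rounds does not stop the sweep at an inside vertex.

Now suppose that the interval starting at $q_{s}$ contains an inside vertex $v$.
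Then $q_{s}$ is inside, as it is live and lies between $z^{*}$ and $v$.
By the above, $v$ is not a break for $q_{s}$.
Therefore $J(v)=J(q_{s})$ and $\alpha(q_{s}) \le \alpha(v) \le \alpha(q_{s})+\Delta$.
This gives the area bound in the current block. The rest of (T2) follows from (T2) for $\cT$.
The sweep to the left is analyzed in the same way.
\localqed
\end{proof}

\medskip\noindent
\emph{Step 4: building suppliers.}
Let $J$ be a new interval from the sweep to the right, let $q$ be its left end, and let $P=\sigma(q)$.
(For the other sweep, exchange left and right.)
The route $P$ crosses $k \le 9$ blocks, which belong to at most three cells.
Let $t_{0}<\dots<t_{k}$ be their boundary rows.
For each $j \in \{1,\dots,k\}$ we build a supplier $\cF_{j}$,
intended for the case that the routes to $J$ begin to branch off from $P$ in the $j$th block.

Let $D$ be the cell containing the $j$th block, and let $x^{*},z^{*}$ be the vertices stored for that block.
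Of $\sigma(x^{*})$ and $\sigma(z^{*})$, let $Q$ be the one that enters $D$ through the port not used by $P$.
Let $B_{j}$ be a copy of the $j$th block with halved prices.
Its ports are seeds at the positions $P(t_{j-1})$ and $Q(t_{j-1})$,
with the weights and keys of the corresponding prefixes of $P$ and $Q$.
If these positions coincide, we skip $j$.

The scheme $\cF_{k}$ consists of $B_{k}$ alone.
For $j<k$, the root of $\cF_{j}$ is a cell $E_{j}$ obtained by concatenating copies of the blocks $j+1,\dots,k$ and multiplying their prices by $4$.
Whenever one of these blocks is the first block of its cell,
we delete the edges that leave its first row outside the port used by $P$.
The left port of $E_{j}$ is a seed at $P(t_{j})$, with the weight and key of the corresponding prefix of $P$.
The right port consists of all larger integers and is attached to $B_{j}$.

For $E_{j}$ the sum in \eqref{eq:prices} is at most $3/4$.
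We regard each boundary row in $E_{j}$ as a copy of the last row of the block above it.
The deletions then ensure that $\cF_{j}$ is derived from $\cS$. So each $\cF_{j}$ is a legitimate supplier of level $\ell-1$.

\begin{claim}
\label{clm:suppliers}
The new table satisfies (T3).
\end{claim}
\begin{proof}
Suppose that $J$ contains an inside vertex. Then $q$ is inside and $P$ is canonical.
Let $\mathcal{R}$ be the set of canonical routes of the inside vertices of $J$, and let $R \in \mathcal{R}$ be the one that ends furthest to the right.
By (T2), all routes in $\mathcal{R}$ start at the same seed, and so cross the same cells through the same ports.
By Observation~\ref{obs:order}, they run between $P$ and $R$.
Let $j \le k$ be the largest index with $P(t_{j-1})=R(t_{j-1})$.
All routes in $\mathcal{R}$ pass through this common vertex. We show that $\cF_{j}$ is faithful.

The route $Q$ is canonical and inside $D$ by Claims~\ref{clm:select} and~\ref{clm:split}.
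It is disjoint from $P$ and $R$, since it enters $D$ through the other port.
Hence $j$ is not skipped, and all seeds of $\cF_{j}$ are exact.
By Claim~\ref{clm:copy}, the copies of $P$, $Q$, and $R$ in $B_{j}$ are canonical.
Take the leftmost and the rightmost of these three as the walls of $B_{j}$.
Exactly one of the two is the copy of $Q$, so they start at different seeds.
They lie between the walls of $D$ and the prices are halved, so (F1) holds with $A_{\ell-1}$.
If $j=k$, then the copies of the routes in $\mathcal{R}$ end between these walls,
at vertices that are exact by Claim~\ref{clm:copy}, and we are done.

Let $j<k$, so that $R(t_{j})>P(t_{j})$.
In row $t_{j}$, a route in $\mathcal{R}$ is either at the position of the seed of $E_{j}$,
or at a position in the right port, which its copy reaches from a seed of $B_{j}$.
It uses no deleted edge.
In both cases $\cF_{j}$ contains a copy of a suffix of the route that starts at an exact seed.
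By Claim~\ref{clm:copy}, this copy is canonical and ends at an exact vertex.
Take the copies of $P$ and $R$ as the walls of $E_{j}$. All the other copies end between them.
By (T2), the sum in (F1) is at most
\[
  4(k-j)\Delta \le 32\Delta = A_{\ell-1}.
\]
Finally, a vertex of the right port that is inside $E_{j}$ is live and lies between $P(t_{j})$ and $R(t_{j})$.
It is therefore inside $B_{j}$, which proves (F2).
\localqed
\end{proof}

\begin{algorithm}
  \caption{Construction of the tables for a scheme of level $\ell \ge 1$. All queries made have level $\ell-1$.}
  \label{alg:tables}
  \begin{algorithmic}[1]
    \Procedure{BuildTables}{$\cS$}
    \For{each cell $C$ of $\cS$, children first}
      \State Assemble the table of the first row of $C$ from its two ports.
      \For{each block of $C$, from top to bottom}
        \State Form all probes, which define $\sigma$ on the last row of the block. \Comment{Step 1}
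        \State Find $x^{*}$ and $z^{*}$ by $\Split$ and by eliminating crossing routes. \Comment{Step 2}
        \State Sweep outward from $x^{*}$ and $z^{*}$ to obtain the new intervals. \Comment{Step 3}
        \State Build the suppliers $\cF_{j}$ of each new interval and store the table. \Comment{Step 4}
      \EndFor
    \EndFor
    \EndProcedure
  \end{algorithmic}
\end{algorithm}

\paragraph{Answering the queries}
Every query on $\cS$ first builds all tables.

For $\Walk(\cS,v)$, we evaluate $\sigma(v)$ and fail if it is undefined.
Otherwise we report its weight and call $\Walk$ on the chosen probe of each block of the root in turn, passing the stream on.
For a paired $\Walk$, we build the tables of both schemes, one after the other.
The two roots have the same blocks, so the probes chosen for a block have roots with the same rows and prices.
We call a paired $\Walk$ on them. The guarantee is Claim~\ref{clm:select}.

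For $\Split(\cS)$, we return the vertices $x^{*},z^{*}$ of the last block of the root. The guarantee is Claim~\ref{clm:split}.

For $\Scan(\cS,p,d,K)$, consider each interval $J$ of the last table that has a position at or beyond $p$ in direction $d$,
and let $p_{J}$ be the first such position.
We call $\Scan(\cF,p_{J},d,K)$ for each supplier $\cF$ of $J$.
Of the returned vertices, we keep those $u$ at or beyond $p$ for which $\sigma(u)$ is defined and has its key outside $K$.
We return the first of these in direction $d$, and fail if there is none.

Let $v$ be as in the guarantee of $\Scan$. By (T1) and (T3), it lies in an interval $J$ with a faithful supplier $\cF$.
The live vertices of $\cF$ from $p_{J}$ to $v$ are copies of inside vertices of $J$.
So they are exact and inside the root of $\cF$, and they include the copy of $v$.
Hence the call on $\cF$ returns this copy, and $v$ is kept.
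A kept vertex before $v$ would be live, hence inside, and so its route $\sigma$ would be canonical. This contradicts the choice of $v$.
The induction is complete.

\paragraph{Space consumption}
The following bounds hold whether or not a frame exists.
Processing a block turns a table with $s$ intervals into one with at most $2(s+65)$ intervals,
and a scheme has at most seven cells with at most three blocks each.
So the numbers of intervals, suppliers, probes, and candidates in one query are bounded by an absolute constant.

A derived scheme is stored in $\Order(1)$ words.
For each cell we record its ports and seeds, the at most three parts of cells of $\cS$ from which it is copied,
the ports of $\cS$ that determine its deleted edges, and the factor $1/2$ or $4$ applied to its prices.
One more bit records whether the keys were replaced as in Step~3.
To test for an edge, or to obtain a price or a key, we follow these references up the recursion stack.
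Each step leads to a single cell of the previous scheme, so this can be done iteratively in polynomial time with $\Order(1)$ words.

All numbers are words.
Prices are powers of $2$ not exceeding $4^{\ell_{0}}H^{3}$, so the sums in \eqref{eq:prices} can be computed exactly.
The weight of a route is the weight of a path in $\Lambda$.
Its key, like an area, is a sum of at most $NH$ products of a price and a position.
Streams are never stored: the query that starts a $\Walk$ consumes it using $\Order(1)$ words.
Thus each active query holds $\Order(1)$ words.
At most $\ell_{0}+1=\Order(\log n)$ queries are active at once, for a total of $\Order(\log^{2} n)$ bits.

\paragraph{Running time}
A query of level $\ell \ge 1$ evaluates $\sigma$ at a bounded number of vertices.
Each evaluation uses the stored tables and makes a bounded number of calls to $\Walk$.
The numbers of eliminations in Step~2, of rounds in Step~3, and of suppliers in Step~4 are bounded as well.
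Hence the query makes at most $c$ recursive calls, all of level $\ell-1$, for an absolute constant $c$.
The recursion tree therefore has $\Order(c^{\ell_{0}})=\Order(H^{3\log c})=n^{\Order(1)}$ nodes.
Apart from its recursive calls, each node takes polynomial time, and so the whole computation does.
\qed
\end{proof}

\section{Concluding Remarks}
We have shown that polynomial time and $\Order(\log^{2} n)$ bits suffice, simultaneously, to find a longest common subsequence.
The exponent of the running time is a large constant, which we have not tried to optimize.
Our argument does not decide whether nearly quadratic time is possible in polylogarithmic space,
or whether $\Order(\log n)$ bits suffice.

Lemma~\ref{lem:main} allows arbitrary integer weights of $\Order(\log n)$ bits, so it gives the same bounds for other problems.
Negating the costs of the operations yields the \emph{edit distance} and an optimal alignment, also when the costs depend on the symbols.
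Weighting each edge by the negated cost of the pair at its head yields the \emph{dynamic time warping} distance for such integer costs.
For a \emph{longest increasing subsequence} of $x_{1},\dots,x_{n}$, give the edge $(v_{i-1,j-1},v_{i,j})$ weight $1$
if exactly $j-1$ entries are smaller than $x_{i}$, and give all other edges weight $0$.
For this last problem, the published space bounds in polynomial time are
$\Order(\sqrt{n}\log n)$ bits~\cite{KiyomiOOST17} and, very recently,
$\sqrt{n}/2^{\Omega(\sqrt{\log n})}$ bits~\cite{MatsumotoK26}.

\end{document}
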